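\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathptmx}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{thm}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Db}{\mathsf{D^b}}
\newcommand{\Dsg}{\mathsf{D_{sg}}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\lo}{\otimes^{\mathbf{L}}}
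\newcommand{\en}{\mathrm{en}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\hh}{H}
\DeclareMathOperator{\cm}{CM}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\md}{\mathsf{mod}}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\rad}{\mathsf{radius}}
\DeclareMathOperator{\depth}{\mathsf{depth}}
\DeclareMathOperator{\pd}{\mathsf{pd}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\Tor}{\mathsf{Tor}}
\DeclareMathOperator{\repdim}{\mathsf{repdim}}

\begin{document}
\baselineskip=15pt

\title[Radius, Rouquier dimension and embedding dimension]{Linear bounds for the radius and the Rouquier dimension\\ in terms of the embedding dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification.} 13C60, 13D09, 14F08}
\thanks{{\em Key words and phrases.} Cohen--Macaulay module, embedding dimension, radius, resolving subcategory, Rouquier dimension, singularity category}

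\begin{abstract}
Let $R$ be a singular complete local ring of embedding dimension $e$ with a perfect coefficient field. In positive characteristic, assume that $R$ is algebraizable. It is proved that the bounded derived category of $R$ has Rouquier dimension at most $5e-3$. If $R$ is Cohen--Macaulay, then the category of maximal Cohen--Macaulay modules is shown to have radius at most $6e-4$. Thus both invariants are bounded independently of the multiplicity and of the equations of $R$. Linear growth is the correct order: for every $e$ we exhibit an Artinian complete intersection whose singularity category has dimension exactly $2e-2$.
\end{abstract}
\maketitle

\section{Introduction}
In this paper $R$ is a commutative Noetherian ring. We write $\md R$ for the category of finitely generated $R$-modules, $\Db(R)$ for its bounded derived category and $\Dsg(R)$ for the singularity category. The totally reflexive modules form a subcategory $\cG(R)$ of $\md R$, and over a Cohen--Macaulay local ring the maximal Cohen--Macaulay modules form a subcategory $\cm(R)$.

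The radius of a subcategory of $\md R$ counts the extensions needed to build it from the syzygies of a single module. Dao and Takahashi \cite{DT} introduced it as a counterpart of Rouquier's dimension of a triangulated category \cite{R2}, and they proved the following.

\begin{thm}[Dao--Takahashi]\label{dt}
If $R$ is a Cohen--Macaulay complete local ring with a perfect coefficient field, then the radius of $\cm(R)$ is finite.
\end{thm}

They also conjectured that a resolving subcategory of finite radius over a Cohen--Macaulay local ring lies in $\cm(R)$, and proved this for complete intersections. Further cases are due to Sadeghi and Takahashi \cite{ST} and to Mifune \cite{Mi}. These results concern whether the radius is finite. Our subject is how large it can be.

The known general upper bounds grow with the singularity. For an Artinian ring one has the Loewy length \cite{R2}. For isolated singularities, Ballard, Favero and Katzarkov \cite{BFK} and Dao and Takahashi \cite{DT2} bound $\dim\Dsg(R)$ in terms of the Loewy length of $R$ modulo its Jacobian ideal, or of the multiplicity of that ideal; see also \cite{KNS} for curves. The finiteness theorems of Rouquier \cite{R2}, Iyengar and Takahashi \cite{IT}, Neeman \cite{Ne} and Aoki \cite{Ao} apply much more widely, but they give no uniform bound. The standard lower bound, by contrast, is the codimension minus one for a complete intersection \cite{BIKO}. As far as we know, it was open whether these invariants are bounded on rings of a fixed embedding dimension, even for plane curve singularities. Our main result says that they are, and that the bound is linear (see Theorems \ref{derived} and \ref{radius}).

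Call a complete local ring with coefficient field $k$ \emph{algebraizable} if it is the completion of a finitely generated $k$-algebra at a maximal ideal with residue field $k$. Artinian rings are examples.

\begin{thm}\label{main}
Let $R$ be a singular complete local ring with a perfect coefficient field $k$. Assume that $k$ has characteristic zero or that $R$ is algebraizable. Let $e$ be the embedding dimension of $R$ and set $c=e-\depth R$. Then the following hold.
\begin{enumerate}[\rm(i)]
\item $\dim\Dsg(R)\le\dim\Db(R)\le2e+3c-3$.
\item $\rad\cG(R)\le2e+3c-3$.
\item If $R$ is Cohen--Macaulay, then $\rad\cm(R)\le3e+3c-4$.
\end{enumerate}
\end{thm}
\noindent
For instance, every complex hypersurface singularity in $e$ variables satisfies $\dim\Db(R)\le2e$ and $\rad\cm(R)\le2e$. There is an affine version as well: every quotient of $k[x_1,\dots,x_e]$, where $e\ge1$, satisfies $\dim\Db(R)\le5e-3$. Combined with \cite{ST}, the theorem yields a gap for the radius. When $\dim R>0$, a resolving subcategory closed under cosyzygies has infinite radius if it contains $k$, and radius at most $5e-3$ otherwise (see Corollary \ref{gap}).

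Our second result shows that a bound in terms of $e$ must grow at least like $2e$ (see Theorem \ref{lower}).

\begin{thm}\label{main2}
Let $R=\CC[x_1,\dots,x_e]/(x_1^m,\dots,x_e^m)$ with $m\ge2e\ge2$. Then $\dim\Dsg(R)=2e-2$, and $R$ has representation dimension $2e$.
\end{thm}
\noindent
The representation dimension of these algebras was known to lie between $e+1$ and $2e$; see \cite{BO}. By the two theorems, the largest value of $\rad\cm(R)$ in embedding dimension $e$, among the Cohen--Macaulay rings of Theorem \ref{main}, lies between $2e-2$ and $6e-4$. We do not determine this value, and we do not treat mixed characteristic.

To prove Theorem \ref{main}, we write $R=Q/I$ with $Q$ regular and pull a free $Q$-resolution of $R$ back to a regular scheme on which it splits locally into monomial pieces. The multiplicities of these monomials are not bounded. We absorb them into a sheaf of dg algebras whose size depends on the multiplicities but whose homological dimension does not. The construction is modelled on the Auslander algebras of Kuznetsov and Lunts \cite{KL} and Orlov \cite{Or}, and it uses a multigraded form of Deligne's d\'ecalage \cite{De}. Truncating a resolution of the diagonal is Rouquier's method for smooth varieties \cite{R2}, and descent of generation along proper maps appears in \cite{Ao,La,Ne}.

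Section 2 fixes notation and treats a family of matrix algebras. In section 3 we build the diagonal bimodule $R$ from external products in boundedly many steps. Theorem \ref{main} is deduced in section 4, and Theorem \ref{main2} is proved in section 5.

\section{Notation and preliminary results}
From now on $k$ is a perfect field. Complexes are graded homologically, so that $\hh_j(X[1])=\hh_{j-1}(X)$, and $\D(R)$ is the derived category of all $R$-modules. We order $\ZZ^r$ componentwise, and $b^+$ denotes the componentwise maximum of $b\in\ZZ^r$ and $0$.

\begin{dfn}
A \emph{filtration} of an object $W$ of a triangulated category, with \emph{factors} $X_1,\dots,X_n$, is a sequence of exact triangles $W_{i-1}\to W_i\to X_i\to W_{i-1}[1]$ with $W_0=0$ and $W_n=W$.
\begin{enumerate}[(i)]
\item For an object $G$, let $|G|_n$ consist of the direct summands of the objects that have a filtration with $n$ factors in $\add G$. Allowing factors in $\add\{G[j]\mid j\in\ZZ\}$ defines $\langle G\rangle_n$. The \emph{dimension} of the category is the least $n$ such that it equals $\langle G\rangle_{n+1}$ for some $G$.
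\item Let $R$ be local and $C\in\md R$. Allowing factors in $\add\{R,\Omega^jC\mid j\ge0\}$ defines a subcategory $[C]_n$ of $\md R$, which contains $|C|_n$. The \emph{radius} of a subcategory $\cX$ of $\md R$ is the least $n$ such that $\cX\subseteq[C]_{n+1}$ for some $C\in\md R$; see \cite[Section 2]{DT}.
\end{enumerate}
\end{dfn}
An extension of an object of $|G|_p$ by an object of $|G|_q$ belongs to $|G|_{p+q}$.

\begin{dfn}\label{adm}
A presentation $R=Q/I$ with $0\ne I\ne Q$ is \emph{admissible} if it is of one of the following types.
\begin{enumerate}[(a)]
\item $Q$ is a regular domain of finite type over $k$.
\item $Q=k[[x_1,\dots,x_e]]$ and $k$ has characteristic zero.
\item $Q=k[[x_1,\dots,x_e]]$, and the presentation is the completion of one of type (a) at a maximal ideal with residue field $k$.
\end{enumerate}
We then set $e=\dim Q$ and $c=\pd_QR$, so that $1\le c\le e$.
\end{dfn}

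A ring as in Theorem \ref{main} has an admissible presentation with the same $e$ and $c$. In characteristic zero this is Cohen's theorem. If $R$ is the completion of $k[X_1,\dots,X_N]/I_0$ at the origin, choose $N-e$ elements of $I_0$ with independent linear parts. Near the origin they define a smooth variety of dimension $e$, which gives a presentation of type (c).

Put $Q^\en=Q\otimes_kQ$ in type (a), and $Q^\en=k[[x_1,\dots,x_e,x_1',\dots,x_e']]$ in types (b) and (c). This is a Noetherian ring with two maps from $Q$ and a surjection onto $Q$. For $Q$-modules or complexes $N$ and $N'$ we set
$$N\boxtimes N'=N\otimes_QQ^\en\otimes_QN',\qquad R^\en=R\boxtimes R.$$

\begin{lem}\label{box}
The functor $\boxtimes$ is exact in each variable. Let $G$ be a bounded complex of $R$-modules and $N$ a complex of finitely generated $Q$-modules. Then, with $R$ acting through $G$, one has $G\boxtimes N\cong\bigoplus_j(G\otimes_QP_j)[j]$ in $\D(R)$, where each $P_j$ is a flat $Q$-module and $P_j=0$ whenever $\hh_j(N)=0$.
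\end{lem}
\begin{proof}
For a finitely generated $Q$-module $V$, the module $Q^\en\otimes_QV$ is $Q\otimes_kV$ or $V[[x_1,\dots,x_e]]$. Both expressions define additive functors from $k$-vector spaces to flat $Q$-modules. Exactness in the first variable follows by passing to direct limits, and the second variable is symmetric. For the last assertion, use that $N$ is homotopy equivalent over $k$ to its homology.
\end{proof}

We need two results from geometry. Part (i) below follows in type (a) from de Jong's theorem \cite[Theorem 4.1]{dJ}, applied to the blow-up of $\fa$. In type (b) it is Hironaka's principalization theorem \cite{Hi}; see also \cite{Te}. Part (ii) is the derived direct summand theorem \cite[Theorem 1.2]{Bh}.

\begin{thm}\label{geom}
Let $Q$ be of type {\rm(a)} or {\rm(b)}, and let $\fa$ be a nonzero ideal of $Q$.
\begin{enumerate}[\rm(i)]
\item There is a projective, surjective and generically finite morphism $Y\to\Spec Q$ such that $Y$ is integral and regular, and $\fa\cO_Y$ is the ideal of a divisor whose support has strict normal crossings.
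\item For every proper surjective morphism $Y\to\Spec Q$, the map $Q\to\RG(Y,\cO_Y)$ is a split monomorphism in $\D(Q)$.
\end{enumerate}
\end{thm}

Next we introduce the local model for our construction. Let $\mu_1,\dots,\mu_r$ be elements of $k[T_1,\dots,T_e]$, of which $s$ are distinct variables and the others are equal to $1$. For $b\in\ZZ^r$, let $J_b$ be the ideal generated by $\prod_i\mu_i^{b_i^+}$. Then $J_bJ_{b'}\subseteq J_{b+b'}$. Fix $h\in\NN^r$, and for $w\in\NN^r$ put
\begin{equation}\label{Bw}
B(w)=\bigoplus_{0\le b,b'\le h}J_{b-b'-w}/J_{b-w}.
\end{equation}
We regard its elements as matrices with row index $b$ and column index $b'$. Matrix multiplication makes $B=B(0)$ a $k$-algebra and $B(w)$ a $B$-bimodule. Let $1_b$ be the diagonal idempotent at $b$. The bound in the next lemma does not depend on $h$, and this is the source of uniformity in our results.

\begin{lem}\label{model}
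For $w,w'\in\NN^r$ the following hold.
\begin{enumerate}[\rm(i)]
\item $B(w)$ is a projective right $B$-module, and multiplication gives $B(w)\otimes_BB(w')\cong B(w+w')$.
\item $B(w)=0$ if $w\ge h$ or $s=0$.
\item $B(w)$ has projective dimension at most $e+s$ over $B\otimes_kB^\op$.
\end{enumerate}
\end{lem}
\begin{proof}
One has $(u^+-v)^+=(u-v)^+$ for $u\in\ZZ^r$ and $v\in\NN^r$. Hence $1_bB(w+w')=1_{(b-w)^+}B(w')$, and in particular $1_bB(w)=1_{(b-w)^+}B$. This proves (i). Part (ii) is clear.

For (iii), first consider the ring $\Lambda_n$ of matrices $(\lambda_{ij})_{0\le i,j\le n}$ with $\lambda_{ij}\in T^{(i-j)^+}k[T]$. Give the monomial $T^l$ in position $(i,j)$ the degree $2l-i+j$. Then $\Lambda_n$ is nonnegatively graded, with degree zero part $k^{n+1}$. View its columns $P_0,\dots,P_n$ as submodules of $k[T]^{n+1}$. For $0<j<n$, the graded radical of $P_j$ is $P_{j-1}+TP_{j+1}$, and $P_{j-1}\cap TP_{j+1}=TP_j$. The graded radicals of $P_0$ and $P_n$ are $TP_1$ and $P_{n-1}$ if $n>0$, while $\Lambda_0=k[T]$. So the graded simple modules have projective dimension at most $2$. Therefore the minimal graded bimodule resolution of $\Lambda_n$ has length at most $2$.

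The matrix ring $\Lambda=(J_{b-b'})_{0\le b,b'\le h}$ is the tensor product over $k$ of $s$ rings of the form $\Lambda_n$, a polynomial ring in $e-s$ variables, and a full matrix algebra over $k$. Hence it has a projective bimodule resolution $P_\bullet$ of length at most $e+s$. The kernel of $\Lambda\to B$ has entry $J_b$ in position $(b,b')$, so as a left module it is a direct sum of copies of $\Lambda1_0$. Since $B1_0=0$, we obtain $B\lo_\Lambda B\cong B$. Thus $B\otimes_\Lambda P_\bullet\otimes_\Lambda B$ is a projective bimodule resolution of $B$. It splits as a complex of right modules. By (i), applying $-\otimes_BB(w)$ gives a projective bimodule resolution of $B(w)$.
\end{proof}

\section{Building the diagonal from external products}
This section is devoted to Theorem \ref{diag}, from which all our upper bounds follow. Until that theorem, $R=Q/I$ is a presentation of type (a) or (b).

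Let $F\to R$ be a Tate resolution \cite{Ta}. Thus $F$ is a graded-commutative dg $Q$-algebra with $F_0=Q$, and each $F_i$ is free of finite rank. Let $\fa$ be the product of the nonzero ideals of minors of the differentials $\partial_1,\dots,\partial_c$, and choose $Y$ as in Theorem \ref{geom}(i). Let $D_1,\dots,D_r$ be the irreducible components of the divisor, and put
$$\cJ_b=\cO_Y\Bigl(-\sum_jb_j^+D_j\Bigr)\quad(b\in\ZZ^r),\qquad\cF=F\otimes_Q\cO_Y.$$
A factor of an invertible ideal is invertible, so each of the chosen ideals of minors extends to some $\cJ_b$. In particular $I\cO_Y=\cJ_a$ for some $a\in\NN^r$.

\begin{lem}\label{split}
Let $y\in Y$ and $\cO=\cO_{Y,y}$. Let $\mu_j\in\cO$ be an equation of $D_j$, with $\mu_j=1$ if $y\notin D_j$. Then $\cF_y$ is a direct sum of complexes $\cO\xi\to\cO\zeta$ with $\partial\xi=\mu^\gamma\zeta$ and $0\le\gamma\le a$. One can take $\gamma=a$ when $\deg\xi=1$, and $\gamma=0$ when $\deg\xi>c$.
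\end{lem}
\begin{proof}
A matrix over a local domain whose ideals of minors are all principal can be diagonalized: some entry divides all the others, and one clears its row and column and uses induction. This applies to every $\partial_i$ over $\cO$, because for $i>c$ the cokernel of $\partial_i$ is projective. Hence $\cF_{i,y}=Z_i\oplus C_i$, where $Z_i$ is the module of cycles. Since $I\ne0$, the complex $\cF$ is exact at the generic point. So $C_i\to Z_{i-1}$ is an injection of free modules of the same rank. It has the same ideals of minors as $\partial_i$, and we diagonalize it as well.

The diagonal entries are monomials in the $\mu_j$ up to units, and they are units when $i>c$. They divide $\mu^a$ because $I$ annihilates the homology of $\cF$. For $i=1$ there is one entry, and it generates $I\cO$. The exponents $\gamma_j$ with $y\notin D_j$ can be chosen freely.
\end{proof}

To the basis elements of a summand with $\deg\xi=i$ we assign the \emph{weights}
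$$w(\zeta)=(i-1)a,\qquad w(\xi)=(i-1)a+\gamma.$$
Every basis element $\eta$ of positive degree then satisfies
\begin{equation}\label{weight}
w(\eta)\ge\max\{1,\deg\eta-1\}\cdot a.
\end{equation}
The bases exist only locally, but the filtration that they define is global. For $b\in\ZZ^r$, let $\cF^b$ be the subcomplex of $\cF$ given by
$$\cF^b_i=\{v\in\cJ_{b-ia}\cF_i\mid\partial v\in\cJ_{b-(i-1)a}\cF_{i-1}\}.$$

\begin{lem}\label{filt}
The following statements hold.
\begin{enumerate}[\rm(i)]
\item The $\cF^b$ decrease as $b$ increases, $\cF^0=\cF$, and $\cF^b\cF^{b'}\subseteq\cF^{b+b'}$.
\item $\cF^b_y=\bigoplus_\eta(\cJ_{b-w(\eta)})_y\,\eta$, where $\eta$ runs over the basis of Lemma \ref{split}.
\item $\cF^{ca}$ is acyclic.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from $\cJ_b\cJ_{b'}\subseteq\cJ_{b+b'}$ and the Leibniz rule.

Consider a summand with $\deg\xi=i$, and let $f\in\cO_{Y,y}$. Then $f\zeta\in\cF^b$ if and only if $f\in\cJ_{b-(i-1)a}$. Also, $f\xi\in\cF^b$ if and only if $f\in\cJ_{b-ia}$ and $f\in\cJ_{b-(i-1)a-\gamma}$. The second of these conditions implies the first, as $\gamma\le a$. This proves (ii).

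If $i\le c$, then $ca\ge w(\xi)$, so $\mu^\gamma\cJ_{ca-w(\xi)}=\cJ_{ca-w(\zeta)}$ at $y$. The same equality holds if $i>c$, since then $\gamma=0$. This proves (iii).
\end{proof}

Now set $h=ca$ and
$$\cA=\bigoplus_{0\le b,b'\le h}\cF^{b-b'}/\cF^b.$$
By Lemma \ref{filt}(i), matrix multiplication makes $\cA$ a sheaf of dg $\cO_Y$-algebras. By Lemma \ref{filt}(iii), the map
\begin{equation}\label{corner}
\cF\longrightarrow\cF/\cF^h=1_h\cA1_h
\end{equation}
is a quasi-isomorphism. Define sheaves $\cB(w)$ by formula \eqref{Bw} with $\cJ$ in place of $J$. Then $\cB=\cB(0)$ is the degree zero part of $\cA$, and it is a dg subalgebra.

Call a coherent $\cB$-bimodule \emph{standard} if each of its stalks is a finite direct sum of stalks of bimodules $\cB(w)$. Lemma \ref{filt}(ii) gives
\begin{equation}\label{terms}
\cA_{i,y}\cong\bigoplus_{\deg\eta=i}\cB(w(\eta))_y.
\end{equation}
So each $\cA_i$ is standard, and $\cA_i=0$ for $i>c$ by \eqref{weight}.

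Let $Z=Y\times_{\Spec Q}\Spec Q^\en\times_{\Spec Q}Y$. It is projective over $Q^\en$, and we identify $Y$ with its diagonal. We use $\boxtimes$ also for the external product of sheaves on $Y$, and put $\cA^\en=\cA\boxtimes\cA^\op$ and $\cB^\en=\cB\boxtimes\cB^\op$. Bimodules on $Y$ become modules over these sheaves of algebras on $Z$. For derived categories of sheaves of dg modules we refer to \cite{Sta}.

\begin{lem}\label{ext}
Let $\cW$ be a standard bimodule.
\begin{enumerate}[\rm(i)]
\item $\cA^\en\lo_{\cB^\en}\cW\cong\cA\otimes_\cB\cW\otimes_\cB\cA$ in $\D(\cA^\en)$.
\item $\Ext^j_{\cB^\en}(\cW,\cH)=0$ for all $j>2e$ and all coherent $\cB^\en$-modules $\cH$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $y\in Y$ be a closed point. Its local ring has dimension $e$, and its residue field $\kappa$ is finite and separable over $k$. Choose a regular system of parameters $y_1,\dots,y_e$ containing equations of the components $D_j$ through $y$. The completion of $\cO_{Z,y}$ is $\kappa[[y_1,\dots,y_e,y_1',\dots,y_e']]$. Hence the map
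$$k[T,T']\longrightarrow\cO_{Z,y},\qquad T_i\mapsto y_i,\quad T_i'\mapsto y_i'$$
is flat, and the elements $y_i-y_i'$ generate the ideal of the diagonal. Both properties pass to generalizations of $y$, so we have such a map at every point $y\in Y$.

Let $s(y)$ be the number of components $D_j$ through $y$. The stalks of $\cB^\en$ and $\cB(w)$ at $y$ are obtained from $B\otimes_kB^\op$ and $B(w)$ by this flat base change, where $B$ is the algebra of Lemma \ref{model} with $s=s(y)$. By Lemma \ref{model}(i), the complexes $B(w)\lo_BB(w')\lo_BB(w'')$ have homology only in degree zero. So the terms of the bounded complex $\cA^\en$ are Tor-independent of $\cW$ over $\cB^\en$, and (i) follows.

By Lemma \ref{model}(ii) and (iii), the sheaf $\mathcal{E}xt^q_{\cB^\en}(\cW,\cH)$ is supported on the set of points $y\in Y$ with $s(y)\ge\max\{1,q-e\}$. This set is closed of dimension at most $e-\max\{1,q-e\}$. Hence $\hh^p(Z,\mathcal{E}xt^q_{\cB^\en}(\cW,\cH))=0$ whenever $p+q>2e$, and the local-to-global spectral sequence gives (ii).
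\end{proof}

\begin{prop}\label{van}
Let $K$ be a dg $\cA^\en$-module with bounded coherent homology such that $\hh_j(K)=0$ for all $j\le2e+3c-3$. Then $\Hom_{\D(\cA^\en)}(\cA,K)=0$.
\end{prop}
\begin{proof}
Put $\overline\cA=\cA/\cB$, and take all tensor products over $\cB$. The normalized bar construction is an exact sequence of dg bimodules
$$\cdots\to\cA\otimes\overline\cA^{\otimes2}\otimes\cA\to\cA\otimes\overline\cA\otimes\cA\to\cA\otimes\cA\to\cA\to0.$$
The terms of the complex $\overline\cA^{\otimes p}$ are direct sums of bimodules $\cA_{i_1}\otimes\cdots\otimes\cA_{i_p}$ with all $i_l\ge1$. By \eqref{terms} and Lemma \ref{model}(i), such a bimodule is standard. By \eqref{weight}, its stalks involve only weights $w\ge ma$, where $m=\sum_l\max\{1,i_l-1\}$. So it is zero unless $m\le c-1$, and in that case
$$p+\sum_li_l=\sum_l(i_l+1)\le3m\le3c-3.$$
In particular the bar construction is finite. Filtering each $\overline\cA^{\otimes p}$ by its terms and using Lemma \ref{ext}(i), we see that $\cA$ has a filtration in $\D(\cA^\en)$ with factors $\cA^\en\lo_{\cB^\en}\cW[j]$, where $\cW$ is standard and $j\le3c-3$. By adjunction,
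$$\Hom_{\D(\cA^\en)}(\cA^\en\lo_{\cB^\en}\cW[j],K)\cong\Hom_{\D(\cB^\en)}(\cW[j],K).$$
This group is zero, because $\Ext^{l-j}_{\cB^\en}(\cW,\hh_l(K))=0$ for every $l$ by Lemma \ref{ext}(ii).
\end{proof}

\begin{thm}\label{diag}
Let $R=Q/I$ be an admissible presentation, and set $n=2e+3c-2$. There exist $G_i,G_i'\in\Db(R)$, for $1\le i\le n$, such that $R$ is a direct summand in $\D(R^\en)$ of an object having a filtration with factors $G_1\boxtimes G_1',\dots,G_n\boxtimes G_n'$. Moreover $\hh_{<0}(G_i)=0$ and $\hh_{<1-e}(G_i')=0$.
\end{thm}
\begin{proof}
Suppose first that the presentation is of type (a) or (b). Let $\cL$ be an ample line bundle on $Y$, so that $\cL\boxtimes\cL$ is ample on $Z$. Starting from $K_0=\cA$, we construct bounded dg $\cA^\en$-modules $K_i$ with coherent terms and $\hh_{<0}(K_i)=0$. Given $K_{i-1}$, a sufficiently high twist of its sheaf of $0$-cycles is generated by finitely many sections. This gives a map
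$$E_i=\bigl(\cA^\en\otimes(\cL\boxtimes\cL)^{-m_i}\bigr)^{\oplus r_i}\longrightarrow K_{i-1}$$
which is surjective on $\hh_0$. Let $K_i[1]$ be its cone. The composite
$$K_0\to K_1[1]\to\cdots\to K_n[n]$$
is zero by Proposition \ref{van}. Hence $\cA$ is a direct summand of its fibre, which has a filtration with factors $E_1,E_2[1],\dots,E_n[n-1]$.

The line bundle $\cL^N\boxtimes\cL^{-N}$ is trivial on the diagonal. Tensoring with it, we may replace $E_i$ by $(\cA^\en\otimes(\cL^{N-m_i}\boxtimes\cL^{-N-m_i}))^{\oplus r_i}$, for any $N$.

Consider the exact functor
$$\Phi:\D(\cA^\en)\longrightarrow\D(F\boxtimes F)\simeq\D(R^\en),\qquad\Phi(K)=\RG(Z,1_hK1_h),$$
where $F\boxtimes F$ acts through \eqref{corner}, and the equivalence comes from Lemma \ref{box}. Since \eqref{corner} is a quasi-isomorphism, we have
$$\Phi(\cA)\cong\RG(Y,\cF)\cong R\lo_Q\RG(Y,\cO_Y),$$
with $R^\en$ acting through $R$. By Theorem \ref{geom}(ii), this object has $R$ as a direct summand.

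To compute $\Phi(E_i)$, take a finite affine cover of $Y$ and use the \v Cech complex in each of the two factors. Since $\boxtimes$ is exact in each variable, we get $\Phi(E_i[i-1])\cong G_i\boxtimes G_i'$, where
$$G_i=\RG(Y,1_h\cA\otimes\cL^{N-m_i}),\qquad G_i'=\RG(Y,\cA1_h\otimes\cL^{-N-m_i})^{\oplus r_i}[i-1].$$
These objects of $\D(F)\simeq\D(R)$ belong to $\Db(R)$, because $Y$ is proper over $Q$. For $N\gg0$ we have $\hh_{<0}(G_i)=0$ by Serre vanishing. The support of $\cA$ has dimension at most $e-1$, so $\hh_{<1-e}(G_i')=0$.

Finally, let the presentation be the completion of a presentation $R_0=Q_0/I_0$ of type (a). After inverting an element of $Q_0$ we may assume that $\pd_{Q_0}R_0=c$. The flat base change $Q_0\otimes_kQ_0\to Q^\en$ takes $R_0$ to $R$, and it takes $G\boxtimes G'$ to $(G\otimes_{Q_0}Q)\boxtimes(G'\otimes_{Q_0}Q)$. So the assertion for $R$ follows from that for $R_0$.
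\end{proof}

\section{Upper bounds for the dimension and the radius}
Here we deduce Theorem \ref{main}. Tensoring the filtration of Theorem \ref{diag} with a module produces unbounded complexes of infinitely generated modules. The following lemma takes us back to $\Db(R)$ without adding factors. The second half of its proof is the argument of \cite[Proposition 2.2.4]{BV}.

\begin{lem}\label{small}
Let $R=Q/I$ be admissible, let $G_1,\dots,G_n\in\Db(R)$, and let $u,s\in\ZZ$. There is an integer $v$ with the following property. Suppose that $W\in\D(R)$ has a filtration with factors
$$X_i=\bigoplus_{j\ge u}(G_i\otimes_QP_{ij})[j]\qquad(1\le i\le n),$$
where the $P_{ij}$ are flat $Q$-modules. Then every direct summand $M\in\Db(R)$ of $W$ with $\hh_{>s}(M)=0$ belongs to $|\bigoplus_{i=1}^n\bigoplus_{j=u}^vG_i[j]|_n$.
\end{lem}
\begin{proof}
Call a morphism $W\to W'$ a \emph{$q$-isomorphism} if it is bijective on $\hh_{\le q}$. Its fibre then has homology in degrees at least $q$. So every morphism from $W$ to a complex with homology in degrees less than $q$ factors through it.

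\textbf{Claim I}. For each $q$ there is a $q$-isomorphism $W\to W'$, where $W'$ has a filtration with factors $X_i'=\bigoplus_{j=u}^{v_i}(G_i\otimes_QP_{ij})[j]$, and the $v_i$ depend only on $q$, $u$ and $G_1,\dots,G_n$.

We use induction on $n$. Take a triangle $X_1\to W\to V\to X_1[1]$, where $V$ has factors $X_2,\dots,X_n$. Choose $v_1$ such that the projection $X_1\to X_1'$ is a $q$-isomorphism, and then $q'>q$ such that $\hh_{\ge q'}(X_1'[1])=0$. By flatness, these choices can be made independently of the $P_{1j}$. By induction there is a $q'$-isomorphism $V\to V'$ of the required kind. The composite $V\to X_1[1]\to X_1'[1]$ factors through $V'$. We obtain a triangle $X_1'\to W'\to V'\to X_1'[1]$ and a morphism to it from the first triangle. The five lemma shows that $W\to W'$ is a $q$-isomorphism.

\textbf{Claim II}. Put $G=\bigoplus_i\bigoplus_{j=u}^{v_i}G_i[j]$. Every morphism $L\to W'$ with $L\in\Db(R)$ factors through an object having a filtration with $n$ factors in $\add G$.

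Again we use induction on $n$. Take a triangle $U\to W'\to X_n'\to U[1]$, where $U$ has factors $X_1',\dots,X_{n-1}'$. For a flat $Q$-module $P$ one has $\Hom(L,G_n[j]\otimes_QP)\cong\Hom(L,G_n[j])\otimes_QP$. Hence $L\to X_n'$ factors through some $C''\in\add G$. Let $L'\in\Db(R)$ be the fibre of $L\to C''$. The map $L'\to W'$ lifts to $U$, and by induction the lift factors through an object $C'$ with $n-1$ factors in $\add G$. Let $C$ be the homotopy pushout of $L\leftarrow L'\to C'$. It is an extension of $C''$ by $C'$, and $L\to W'$ factors through it.

Now take $q=s+1$ and $v=\max_iv_i$. The retraction $W\to M$ factors through $W'$, so $M$ is a direct summand of $W'$. Claim II, applied to $M\to W'$, finishes the proof.
\end{proof}

The next result contains Theorem \ref{main}(i), since $\Dsg(R)$ is a quotient of $\Db(R)$.

\begin{thm}\label{derived}
Let $R=Q/I$ be an admissible presentation, and set $n=2e+3c-2$. There exists $G\in\Db(R)$ with $\hh_{<0}(G)=0$ such that $\Db(R)=\langle G\rangle_n$ and $M[e-1]\in|G|_n$ for all $M\in\md R$. In particular,
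$$\dim\Db(R)\le2\dim Q+3\pd_QR-3.$$
\end{thm}
\begin{proof}
Let $M\in\Db(R)$. Apply to Theorem \ref{diag} the functor $-\lo_RM:\D(R^\en)\to\D(R)$, formed with the second action of $R$. It takes $R$ to $M$, and $G_i\boxtimes G_i'$ to $G_i\boxtimes(G_i'\lo_RM)$. By Lemmas \ref{box} and \ref{small}, we get $M\in\langle\bigoplus_iG_i\rangle_n$.

If $M$ is a module, then $\hh_{<1-e}(G_i'\lo_RM)=0$. So Lemma \ref{small} applies with $u=1-e$ and $s=0$, and it provides an integer $v\ge u$ independent of $M$. The complex $G=\bigoplus_i\bigoplus_{j=0}^{v+e-1}G_i[j]$ has the required properties.
\end{proof}

We now pass from complexes to modules. Let $R$ be local, and let $X\in\Db(R)$ satisfy $\hh_{>0}(X)=0$. Choose a bounded below resolution $P$ of $X$ by finitely generated free modules, and let $\Theta X$ be the cokernel of $P_1\to P_0$. This module is well defined up to free summands. One has $\Theta(M[-t])=\Omega^tM$ for a module $M$ and $t\ge0$.

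\begin{lem}\label{theta}
Let $R$ be a local ring and $X\in\Db(R)$.
\begin{enumerate}[\rm(i)]
\item If $\hh_{>0}(X)=0$ and $L\in|X|_n$, then $\Theta L\in|R\oplus\Theta X|_n$.
\item Let $R$ be Cohen--Macaulay with a canonical module $\omega$, and put $X^\dagger=\mathbf{R}\!\Hom_R(X,\omega)$. If $\hh_{<0}(X)=0$, then $\hh_{>0}(X^\dagger)=0$ and $\Theta(X^\dagger)\in\cm(R)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) An exact triangle $L'\to L\to L''\to L'[1]$ is represented by a degreewise split exact sequence of free resolutions. If $\hh_1(L'')=0$, this sequence induces an exact sequence $0\to\Theta L'\to\Theta L\to\Theta L''\to0$. As $\Theta$ is additive up to free summands, the assertion follows.

(ii) The first assertion is clear. Put $d=\dim R$. Local duality shows that $X^\dagger$ has no local cohomology in cohomological degrees less than $d$. For a free resolution $P$ of $X^\dagger$, the subcomplex $P_{<0}$ has none in cohomological degrees at most $d$. The triangle $P_{<0}\to X^\dagger\to\Theta(X^\dagger)\to P_{<0}[1]$ now gives $\depth\Theta(X^\dagger)\ge d$.
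\end{proof}

\begin{thm}\label{radius}
Let $R$, $e$ and $c$ be as in Theorem \ref{main}.
\begin{enumerate}[\rm(i)]
\item There exist $t\ge0$ and $C\in\md R$ such that $\Omega^tM\in|C|_{2e+3c-2}$ for all $M\in\md R$. In particular, $\rad\cG(R)\le2e+3c-3$.
\item If $R$ is Cohen--Macaulay, then $\cm(R)=|C|_{3e+3c-3}$ for some $C\in\cm(R)$. In particular, $\rad\cm(R)\le3e+3c-4$.
\end{enumerate}
\end{thm}
\begin{proof}
Take $n$ and $G$ from Theorem \ref{derived}.

(i) Choose $t\ge0$ such that $X=G[1-e-t]$ has no homology in positive degrees. For every module $M$ we have $M[-t]\in|X|_n$. Hence $\Omega^tM\in|R\oplus\Theta X|_n$ by Lemma \ref{theta}(i). A totally reflexive module is a $t$-th syzygy up to free summands, so the second assertion follows.

(ii) Let $M\in\cm(R)$. Then $M^\dagger$ is a module, so $M^\dagger[e-1]\in|G|_n$. Dualizing gives $M[1-e]\in|G^\dagger|_n$. By Lemma \ref{theta}, the module $C_0=R\oplus\Theta(G^\dagger)$ satisfies $\Omega^{e-1}M\in|C_0|_n$. This holds for every maximal Cohen--Macaulay module, and so also for $M^\dagger$.

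A free resolution gives a filtration of $M^\dagger$ whose factors lie in $\add R,\dots,\add R[e-2]$, followed by $(\Omega^{e-1}M^\dagger)[e-1]$. Therefore
$$M^\dagger\in|X|_{n+e-1},\qquad\text{where }X=C_0[e-1]\oplus\bigoplus_{j=0}^{e-2}R[j].$$
Dualizing and using Lemma \ref{theta} again, we find $M\in|C|_{n+e-1}$ with $C=R\oplus\Theta(X^\dagger)\in\cm(R)$. The opposite inclusion holds because $\cm(R)$ is closed under extensions and direct summands.
\end{proof}

This completes the proof of Theorem \ref{main}. It has the following consequence for resolving subcategories.

\begin{cor}\label{gap}
Let $R$, $e$ and $c$ be as in Theorem \ref{main}, with $\dim R>0$. Let $\cX$ be a resolving subcategory of $\md R$.
\begin{enumerate}[\rm(i)]
\item Suppose that $\cX$ is closed under cosyzygies. Then $\rad\cX=\infty$ if $k\in\cX$, and $\rad\cX\le2e+3c-3$ otherwise.
\item Suppose that $R$ is a complete intersection, or that $R$ is Cohen--Macaulay and $\cX$ is closed under $R$-duals. Then $\rad\cX$ is either infinite or at most $3e+3c-4$.
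\end{enumerate}
\end{cor}
\begin{proof}
(i) If $k\in\cX$, apply \cite[Theorem 4.4]{DT}. Otherwise $\cX\subseteq\cG(R)$ by \cite[Theorem 1.3]{ST}, and Theorem \ref{radius}(i) applies.

(ii) If the radius is finite, then $\cX\subseteq\cm(R)$ by \cite[Theorem I]{DT} or \cite[Theorem 1.2]{ST}. Now use Theorem \ref{radius}(ii).
\end{proof}

\section{Complete intersections of large dimension}
In this last section we prove Theorem \ref{main2}. We use the ghost lemma \cite[Lemma 4.11]{R2}: if $p$ composable natural transformations of cohomological functors each vanish on all shifts of an object $G$, then their composite vanishes on $\langle G\rangle_p$. Two sources of such transformations are combined. One is a generic member of a family of modules, following an idea of Oppermann \cite{Op}. The other is a Koszul object, as in \cite{BIKO}. Each contributes $e-1$ transformations.

\begin{thm}\label{lower}
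Let $Q=\CC[x_1,\dots,x_e]$ and $R=Q/(x_1^m,\dots,x_e^m)$ with $m\ge2e\ge2$. Then
$$\dim\Dsg(R)=2e-2,\qquad\repdim R=2e,\qquad\rad\cm(R)\ge2e-2.$$
\end{thm}
\begin{proof}
The algebra $\CC[x]/(x^m)$ has representation dimension $2$, and representation dimension is subadditive on tensor products over a perfect field \cite{Xi}. For a nonsemisimple self-injective algebra one has $\dim\Dsg(R)+2\le\repdim R$ by \cite{R1}. Also $\dim\Dsg(R)\le\rad\cm(R)$ by \cite[Proposition 2.4]{DT}. So it suffices to show that $\Dsg(R)\ne\langle G\rangle_{2e-2}$ for every $G\in\Db(R)$. We may assume that $e\ge2$.

The complex $G$ is defined over a finitely generated subfield $k_0$ of $\CC$. Choose $t_2,\dots,t_e\in\CC$ algebraically independent over $k_0$. Choose $k_0$-derivations $\delta_2,\dots,\delta_e$ of $\CC$ with $\delta_i(t_i)=1$ and $\delta_i(t_j)=0$ for $j\ne i$, and extend them coefficientwise to $Q$ and $R$. For a complex $X$, let $R$ act on $X\oplus X$ by
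$$f\cdot(u,v)=(fu,\,fv+\delta_i(f)u).$$
This is a functorial extension of $X$ by $X$, so it defines a natural morphism $\kappa_i:X\to X[1]$ on $\Db(R)$. If $X$ is defined over $k_0$, the extension is split by $u\mapsto(u,\delta_iu)$. By naturality, $\kappa_i$ therefore induces the zero map on $\Ext_R^*(G,X)$ for every $X$.

Put $g_1=x_1^e$ and $g_i=x_i-t_ix_1$ for $2\le i\le e$. Let $J=(g_1,\dots,g_e)$ and $N=Q/J\cong\CC[x_1]/(x_1^e)$. Since $(x_1,\dots,x_e)^e\subseteq J$, we have $x_i^m\in J^2$. In particular $N$ is an $R$-module. Set $\kappa=\kappa_2\cdots\kappa_e\in\Ext_R^{e-1}(N,N)$.

The ring $S=\CC[\chi_1,\dots,\chi_e]$ of cohomology operators, where $\deg\chi_i=2$, acts centrally on $\Db(R)$. All the modules $\Ext_R^*(X,X')$ are finitely generated over it; see \cite{AS}.

\textbf{Claim}. $\Ext_R^*(N,N)$ is a free $S$-module, and $\kappa$ is part of a basis.

Write $x_i^m=\sum_ja_{ij}g_j$ with $a_{ij}\in J$. By \cite[Theorem 4]{Ta}, an $R$-free resolution of $N$ is obtained by adjoining exterior variables $V_j$ with $\partial V_j=g_j$ and divided power variables $U_i$ with $\partial U_i=\sum_ja_{ij}V_j$. Its differential becomes zero under $\Hom_R(-,N)$, and $\chi_i$ is induced, up to sign, by differentiation with respect to $U_i$. This proves freeness. It also shows that the restriction map $\Ext_R^*(N,N)\to\Ext_Q^*(N,N)$ kills the multiples of the $\chi_i$.

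The algebra $\Ext_Q^*(N,N)$ is the exterior algebra over $N$ on $\Hom_N(J/J^2,N)$, with dual basis $g_1^*,\dots,g_e^*$. The class $\kappa_i$ restricts to the homomorphism $g\mapsto\delta_i(g)$, which is $-x_1g_i^*$. Hence $\kappa$ restricts to $\pm x_1^{e-1}g_2^*\wedge\dots\wedge g_e^*$, which is nonzero. Thus $\kappa\notin(\chi_1,\dots,\chi_e)\Ext_R^*(N,N)$, and the claim is proved.

For $X\in\Db(R)$ put $H_X=\Ext_R^*(-,X)[\chi_1^{-1}]$. This cohomological functor vanishes on perfect complexes, so it is defined on $\Dsg(R)$. For $2\le i\le e$, choose successively $\ell_i=\chi_i-u_i\chi_1$, with $u_i\in\CC$, which acts injectively on $H_N(G)/(\ell_2,\dots,\ell_{i-1})H_N(G)$. This is possible because the module has finitely many associated primes in $S[\chi_1^{-1}]$, and each of them excludes at most one value of $u_i$.

Set $N_1=N$, and let $N_i$ be the fibre of $\ell_i:N_{i-1}\to N_{i-1}[2]$. By induction, $H_{N_i}(G)$ is a shift of $H_N(G)/(\ell_2,\dots,\ell_i)H_N(G)$, and the map $H_{N_i}(G)\to H_{N_{i-1}}(G)$ is zero. So each of the $2e-2$ morphisms
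$$N_e\to N_{e-1}\to\cdots\to N_1=N\xrightarrow{\kappa_e}N[1]\to\cdots\xrightarrow{\kappa_2}N[e-1]$$
induces a natural transformation which vanishes on all shifts of $G$.

By the claim, the sequence $\ell_2,\dots,\ell_e$ is regular on $\Ext_R^*(N,N)$. Hence composition with $N_e\to N$ induces an isomorphism
$$\Ext_R^*(N,N)/(\ell_2,\dots,\ell_e)\Ext_R^*(N,N)\cong\Ext_R^*(N_e,N).$$
This is a free $\CC[\chi_1]$-module in which the image of $\kappa$ is a basis element. So the composite of the $2e-2$ transformations is nonzero on the identity of $N_e$. The ghost lemma shows that $N_e\notin\langle G\rangle_{2e-2}$ in $\Dsg(R)$.
\end{proof}

\end{document}
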